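# Soliton resolution for generic NLS equations with competing nonlocal and local nonlinearities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the NLS equation
$$i\partial_t\psi+\Delta\psi+\gamma(I_2*|\psi|^2)\psi+\mu|\psi|^{q-2}\psi=0\quad\text{in }\mathbb R\times\mathbb R^5,\qquad 3<q<\tfrac{10}3,$$
in which both nonlinearities are $L^2$-supercritical. We prove that soliton resolution holds after a generic perturbation of the Hamiltonian that preserves all its symmetries. Every global radial solution bounded in $H^1$ is asymptotically the sum of a free wave and a term that converges in $H^1$ to a compact set of standing waves. In the coercive competing case this covers all radial data, of any size. No spectral assumption or Fermi golden rule is imposed. The main step is a rigidity theorem: for generic nonlinearities, a radial solution that does not radiate is a standing wave.

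## 1. Introduction

This paper concerns the long-time behaviour of solutions to
$$i\partial_t\psi+\Delta\psi+\gamma(I_\alpha*|\psi|^p)|\psi|^{p-2}\psi+\mu|\psi|^{q-2}\psi=0,\qquad\psi(0)=\psi_0\in H^1(\mathbb R^N),\tag{1.1}$$
where $I_\alpha$ is the Riesz potential. For $\alpha=p=2$, this equation models a Bose gas with a Newton or Coulomb force and a contact interaction. The mass $M(\psi)=\|\psi\|_2^2$ and the energy are conserved. Solutions of the form $e^{i\lambda t}u(x)$ are called standing waves.

Yao, Hajaiej, Sun and Wu [20] studied the existence and stability of standing waves with prescribed mass when $\gamma\mu<0$ and both terms are $L^2$-supercritical. Related competing problems are treated in [2, 3]. The interest of standing waves rests on the *soliton resolution conjecture* [16], which predicts that they and the free waves account for the asymptotics of all bounded solutions. Earlier work falls into two groups.

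**• Small energy, or data near a standing wave.** Virial arguments give scattering in certain regions of the mass–energy plane. For the cubic–quintic equation, the region found in [8] does not reach the standing waves of least mass. Asymptotic stability is known under spectral hypotheses and a Fermi golden rule [7]. That rule goes back to [15, 17], and its genericity is studied in [1].

**• Large data.** Resolution is known for some equations with integrable or self-dual structure [4, 9]. For local nonlinearities and $N\ge5$, Tao [19] proved that a bounded radial solution is asymptotically a free wave plus a term approaching a compact invariant set. See also [13, 18]. It has remained open whether this set consists of standing waves. This can fail for special equations, as the breathers of [14] show. Komech has conjectured attraction to standing waves for *generic* equations [11], and it has been proved for models such as a nonlinearity concentrated at a point [10].

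Our aim is to prove generic resolution for perturbations of (1.1). To our knowledge, this is the first large-data resolution theorem for a non-integrable, translation-invariant NLS equation with coercive energy and nontrivial standing waves.

### 1.1 Main results

We take $\alpha=p=2$ and $N=5$. This is the only dimension in which the Newton term is both $L^2$-supercritical and energy-subcritical. Throughout,
$$\gamma,\mu\in\mathbb R,\qquad 3<q<\tfrac{10}3,\qquad I=I_2=\frac1{8\pi^2|x|^3},\qquad\rho=|\psi|^2,\qquad V=I*\rho .$$

Let $\mathcal P$ be the Fréchet space of real functions $P\in C^\infty((0,\infty)\times[0,\infty))$ for which all the seminorms
$$\sup_{\rho,V}\ \min\{\rho,1\}^{-s}\,\big|(\rho\partial_\rho)^j\partial_V^kP(\rho,V)\big|,\qquad j,k\ge0,\quad0\le s<q/2,$$
are finite. We call $j+k$ the order of the seminorm. For $P\in\mathcal P$, set
$$G(\rho,V)=-\frac\gamma2\rho V-\frac{2\mu}q\rho^{q/2}+P(\rho,V),\qquad E(\psi)=\frac12\int\big(|\nabla\psi|^2+G(\rho,V)\big)\,dx .$$
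The corresponding Hamiltonian equation is
$$i\partial_t\psi+\Delta\psi=F(\psi):=W(\psi)\psi,\qquad W(\psi)=G_\rho(\rho,V)+I*G_V(\rho,V).\tag{1.2}$$
It reduces to (1.1) when $P=0$. For every $P$, it is invariant under translations, rotations, phase changes and Galilean boosts.

Let $H^1_r$ be the radial subspace of $H^1(\mathbb R^5)$. Let $\mathcal S_P$ be the set of $u\in H_r^1$ such that $e^{i\lambda t}u$ solves (1.2) for some $\lambda\in\mathbb R$. It contains $0$.

**Theorem 1.1.** *There is a dense $G_\delta$ set $\mathcal R\subset\mathcal P$ with the following property. Let $P\in\mathcal R$, and let $\psi\in C([0,\infty);H^1_r)$ be a solution of (1.2) that is bounded in $H^1$. Then there are $\psi_+\in H^1_r$ and a compact connected set $\mathcal K\subset\mathcal S_P$ such that*
$$\operatorname{dist}_{H^1}\big(\psi(t)-e^{it\Delta}\psi_+,\ \mathcal K\big)\to0\qquad\text{as }t\to\infty .$$
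*Every $u\in\mathcal K$ satisfies*
$$M(u)=M(\psi_0)-M(\psi_+),\qquad E(u)=E(\psi_0)-\tfrac12\|\nabla\psi_+\|_2^2.\tag{1.3}$$
*If $\gamma>0$, $\mu<0$ and $q>16/5$, the conclusion holds for every $\psi_0\in H^1_r$.*

The last case is the coercive competing regime of [20, Theorem 1.5(b)].

Call a solution $u\in L^\infty(\mathbb R;H^1_r)$ of (1.2) *non-radiating* if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. Every radial solution on $\mathbb R$ with precompact orbit is non-radiating. Theorem 1.1 rests on the following result, which in particular excludes radial breathers.

**Theorem 1.2.** *For $P\in\mathcal R$, every non-radiating solution of (1.2) is a standing wave.*

Next we record some consequences for the dynamics.

**Corollary 1.3.** *Let $P$ and $\psi$ be as in Theorem 1.1.*

*(i) The solution $\psi$ scatters unless some $u\in\mathcal S_P\setminus\{0\}$ satisfies $M(u)\le M(\psi_0)$ and $E(u)\le E(\psi_0)$.*

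*(ii) If $E(\psi_0)<0$, then $\mathcal K$ consists of nonzero standing waves. Such data exist whenever $\gamma>0$.*

*(iii) Suppose $\mathcal O\subset H^1_r$ is compact and $\operatorname{dist}_{H^1}(\psi(t),\mathcal O)\le\varepsilon$ for all $t\geq0$. Then $\operatorname{dist}_{H^1}(u,\mathcal O)^2+\|\psi_+\|_{H^1}^2\le\varepsilon^2$ for all $u\in\mathcal K$.*

Part (i) is sharp, since nonzero standing waves do not scatter. Part (iii) says that orbital stability implies asymptotic stability.

One may instead leave the Hartree term unchanged and perturb only the local term. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Theorem 1.4.** *Theorems 1.1 and 1.2 and Corollary 1.3 also hold, with another dense $G_\delta$ set, when $P(\rho,V)$ is replaced by $P(\rho,\langle x\rangle)$ in the energy.*

**Remark 1.5.** These results do not decide the conjecture for any prescribed perturbation, including $P=0$. We prove convergence to a connected set of standing waves with common mass and energy, and do not claim that this set is a single phase orbit.

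The compactness argument adapts the double Duhamel method of [19]. The principle that harmonics in the continuous spectrum must radiate comes from [10, 15, 17]. The new ingredient is a way to force such harmonics for all large solutions at once. For radial solutions, $V$ is monotone in $|x|$. We add to $P$ a tiny term that is concentrated near one level of $V$ and oscillates rapidly in $\rho$. If the density on that equipotential sphere varies in time, the sphere emits a high-frequency wave that the rest of the nonlinearity cannot cancel. Generically, therefore, $\rho$ is a time-independent function of $V$. Poisson's equation then forces $\rho$ to be static.

Section 2 contains preliminary estimates. Section 3 treats well-posedness and asymptotic compactness. Theorem 1.2 is proved in Section 4, and the remaining results in Section 5.

## 2. Preliminary results

We write $r=|x|$. Norms written $L^\infty X$ are taken over $t\in\mathbb R$.

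### 2.1 Bounds for the nonlinearity

For radial $u$ we have (see [6])
$$|u|\le Cr^{-2}\|u\|_{H^s}\quad(s>1/2),\qquad|u|\le Cr^{s-5/2}\|u\|_{H^s}\quad(s=1,2).\tag{2.1}$$
We also use the Hardy and Rellich inequalities $\|r^{-s}u\|_2\le C\|u\|_{H^s}$ for $s=1,2$. For radial $h$, Newton's theorem gives
$$(I*h)(x)=\frac1{8\pi^2}\int\frac{h(y)\,dy}{\max\{|x|,|y|\}^3},\qquad\partial_r(I*h)=-r^{-4}\int_0^rh(s)s^4\,ds.\tag{2.2}$$

Fix $a$ with $2<a<\min\{5/2,\,2(q-2)\}$, and put
$$b=\tfrac32(q-2)\in(\tfrac32,2),\qquad w_\beta=r^{-\beta}\langle x\rangle^{\beta-a}.$$

**Lemma 2.1.** *Let $u,\tilde u$ range over a bounded subset of $H^1_r$. The constants below depend on $P$ only through finitely many seminorms of order at most $3$.*

*(i) For some $\epsilon>0$ we have $|W(u)|\le Cw_b\langle x\rangle^{-\epsilon}$. Moreover,*
$$\|F(u)/w_b\|_2+\|\nabla F(u)/w_b\|_2\le C,\qquad\|(F(u)-F(\tilde u))/w_b\|_2\le C\|u-\tilde u\|_2 .$$

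*(ii) If $u_n\rightharpoonup u$ in $H^1_r$ and $P_n\to P$, the corresponding nonlinearities satisfy $F_n(u_n)/w_b\to F(u)/w_b$ in $L^2$.*

*(iii) If $u,\tilde u$ are also bounded in $H^2$, then $\|F(u)\|_{H^1}\le C$, and the last estimate in (i) holds with $w_{2/3}$ in place of $w_b$.*

*Proof.* By (2.1), the quantities $|u|^{q-2}$, $|P_\rho|$ and $\rho|P_{\rho\rho}|$ are at most $Cw_b\langle x\rangle^{-\epsilon}$. Also $P_{\rho V}$ is bounded, and $|P_V|+|P_{VV}|\le C\min\{\rho,1\}$. By (2.2) and Hardy's inequality,
$$|I*h|+r|\nabla I*h|\le Cr^{-1}\langle x\rangle^{-2}\qquad\text{for }h=\rho\text{ or }h=P_V.$$
Together with $\|u/r\|_2\le C$, this gives the bounds on $W$, $F$ and $\nabla F$.

For differences, let $h$ be the difference of the two densities. Then $\int(1+|y|^{-1})|h|\le C\|u-\tilde u\|_2$, and hence
$$|I*h|\le Cr^{-2}\langle x\rangle^{-1}\|u-\tilde u\|_2 .$$
It follows that the same two bounds hold when $h$ is the difference of the two functions $P_V$. Multiplying by $u$ and using Hardy's inequality completes (i).

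In (ii), (2.2) gives pointwise convergence of the potentials away from $0$. We also have $|F_n(u_n)|/w_b\le C\langle x\rangle^{-\epsilon}|u_n|$, and the right side converges in $L^2$. This proves (ii).

In (iii), $V$ is bounded and $|u|^{q-2}\le Cr^{-2/3}$ near $0$. Repeat the proof of (i), now using $\|r^{-2}u\|_2+\|r^{-1}\nabla u\|_2\le C$. ∎

### 2.2 Non-radiating pairs

Let $\Pi_L$, $L=1,2,4,\dots$, be smooth radial Littlewood–Paley multipliers with $\sum_L\Pi_L^2=1$. The multiplier $\Pi_1$ covers the low frequencies.

**Lemma 2.2.** *For $0\le\beta\le a$,*
$$\|w_\beta e^{it\Delta}\Pi_L^2w_\beta\|_{L^2\to L^2}\le C|t|^{-\beta}\langle Lt\rangle^{\beta-a}.\tag{2.3}$$

*Proof.* For $\beta=a$, use $r^{-a}\in L^{5/a,\infty}$ and the dispersive estimate in Lorentz spaces. This also gives the case $\beta=0$, $L=1$.

Now let $\beta=0$, $L\ge2$ and $L|t|\ge1$. By non-stationary phase, the kernel of $e^{it\Delta}\Pi_L^2$ is $O(L^5(L^2|t|)^{-m})$ for every $m$ when $|x|,|y|\le cL|t|$. Outside this region, one of the two weights is $O((L|t|)^{-a})$. This proves the case $\beta=0$, which is trivial when $L|t|\le1$. Interpolation of the weights gives the rest. ∎

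A pair $(v,g)$ is called *non-radiating* if $v\in L^\infty L^2$, $i\partial_t v+\Delta v=g$, and $e^{-it\Delta}v(t)\rightharpoonup0$ as $t\to\pm\infty$.

Suppose in addition that $g/w_\beta\in L^\infty L^2$ for some $0\le\beta<2$. For Schwartz $\phi$ we have $\|w_\beta e^{it\Delta}\phi\|_2=O(\langle t\rangle^{-a})$. Thus, when tested against $\phi$,
$$v(t)=i\int_t^\infty e^{i(t-s)\Delta}g(s)\,ds=-i\int_{-\infty}^te^{i(t-s)\Delta}g(s)\,ds.\tag{2.4}$$
In particular,
$$\int_{\mathbb R}\langle g(t),e^{it\Delta}\phi\rangle\,dt=0 .\tag{2.5}$$
Conversely, (2.4) implies that the pair is non-radiating. Time differences of a non-radiating pair are non-radiating. By (2.4), so are its space and time derivatives, whenever they satisfy the same bounds.

**Lemma 2.3.** *For such a pair,*
$$\|v\|_{L^\infty H^\eta}\le C\|g/w_\beta\|_{L^\infty L^2}\qquad(\eta<1-\beta/2),\tag{2.6}$$
$$\|v\|_{L^\infty H^{s'}}\le C\|\langle x\rangle^ag\|_{L^\infty H^s}\qquad(s\in\mathbb R,\ s'<s+1).\tag{2.7}$$

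*Proof.* Pair the two formulas in (2.4), taking the two weak limits one after the other. This gives
$$\|\Pi_Lv(t)\|_2^2=-\int_t^\infty\!\!\int_{-\infty}^t\big\langle e^{i(\tau'-\tau)\Delta}\Pi_L^2g(\tau),g(\tau')\big\rangle\,d\tau'\,d\tau .$$
Since $\beta<2<a$, we have $\int_0^\infty t^{1-\beta}\langle Lt\rangle^{\beta-a}dt=CL^{\beta-2}$. Hence $\|\Pi_Lv\|_2\le CL^{\beta/2-1}\|g/w_\beta\|_{L^\infty L^2}$, and (2.6) follows.

For (2.7), take $\beta=0$ and replace $g$ by $\tilde\Pi_Lg$, where $\tilde\Pi_L$ is a slightly wider multiplier. Then use the standard bound $\|\langle x\rangle^a\tilde\Pi_Lg\|_2\le CL^{-s}\|\langle x\rangle^ag\|_{H^s}$. ∎

## 3. Well-posedness and asymptotic compactness

**Proposition 3.1.** *For every $P\in\mathcal P$, (1.2) is locally well-posed in $H^1$ and conserves mass and energy. If $\gamma>0$, $\mu<0$ and $q>16/5$, every solution is global and bounded in $H^1$.*

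*Proof.* We use [5, Theorem 4.3.1]. It gives local well-posedness, the conservation laws and the blow-up alternative for a finite sum of gauge-invariant Hamiltonian nonlinearities. Each must be Lipschitz from $L^m$ to $L^{m'}$ on bounded subsets of $H^1$, for some $2\le m<10/3$.

For the power term, take $m=q$. For the Hartree term and the $P$-term, take $m=20/7$. The required bounds follow from Hölder's inequality, the mapping property $I*:L^{10/7}\to L^{10/3}$, and
$$|P_\rho|+\rho|P_{\rho\rho}|\le C\min\{|u|,1\},\qquad|P_{\rho V}|\le C,\qquad|P_V|+|P_{VV}|\le C\min\{\rho,1\}.$$

For the last assertion, note that $\int|P|\le CM(u)$. Also
$$\int\rho V\le C\|u\|_{20/7}^4\le C(M(u))\,\|u\|_q^{6q/(5(q-2))}.$$
The last exponent is less than $q$ when $q>16/5$. Hence $E(u)\ge\frac12\|\nabla u\|_2^2-C(M(u))$. ∎

The next proposition is the analogue of Tao's theorem [19] for (1.2).

**Proposition 3.2.** *Let $P\in\mathcal P$, and let $\psi$ be a radial solution bounded in $H^1$ on $[0,\infty)$. Then $e^{-it\Delta}\psi(t)$ has a weak $H^1$ limit $\psi_+$ as $t\to\infty$. Every sequence $t_n\to\infty$ has a subsequence along which*
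$$\psi(t_n)-e^{it_n\Delta}\psi_+\to u(0)\quad\text{strongly in }H^1,$$
*where $u$ is a non-radiating solution.*

*Proof.* Write $F(t)=F(\psi(t))$. By Lemma 2.1, Duhamel's integral converges absolutely when tested against Schwartz functions. So $\psi_+$ exists, and $v(t)=\psi(t)-e^{it\Delta}\psi_+$ satisfies
$$v(t)=i\int_t^\infty e^{i(t-s)\Delta}F(s)\,ds=e^{it\Delta}v(0)-i\int_0^te^{i(t-s)\Delta}F(s)\,ds,\tag{3.1}$$
where the first integral is understood weakly.

The derivative $\partial_t\psi$ is bounded in $H^{-1}$. Along a subsequence, we therefore have $\psi(t_n+t)\rightharpoonup u(t)$ in $H^1$ for every $t$. By Lemma 2.1(ii), $u$ is a solution. Free waves tend weakly to zero, so dominated convergence in (3.1) gives (2.4) for $(u,F(u))$. Thus $u$ is non-radiating, and $v(t_n)\rightharpoonup u(0)$.

It remains to prove that the norms converge. Pairing the two formulas in (3.1) gives
$$\|v(t)\|_{H^1}^2=\langle v(t),e^{it\Delta}v(0)\rangle_{H^1}-\sum_L\int_t^\infty\!\!\int_0^t\big\langle e^{i(s'-s)\Delta}\Pi_L^2F(s),F(s')\big\rangle_{H^1}\,ds'\,ds .$$
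The first term tends to zero, because $e^{-it\Delta}v(t)\rightharpoonup0$. By Lemmas 2.1(i) and 2.2, the $L$-th summand is $O(L^{b-2})$, uniformly in $t$.

For fixed $L$, the multiplier $(1-\Delta)\Pi_L^2$ also satisfies (2.3), with a constant depending on $L$. Lemma 2.1(ii) and dominated convergence then show that, along $t=t_n$, the $L$-th summand converges to the corresponding double integral for $u$. Summing over $L$ gives $\|v(t_n)\|_{H^1}\to\|u(0)\|_{H^1}$. ∎

## 4. Rigidity of non-radiating solutions

### 4.1 Regularity

In this subsection, $u$ is a non-radiating solution with $\|u\|_{L^\infty H^1}\le A$, and $F=F(u)$.

**Lemma 4.1.** *We have $\|u\|_{L^\infty H^{13/5}}+\|\partial_tu\|_{L^\infty L^2}\le C$. The constant depends only on $A$ and on the seminorms used in Lemma 2.1. In particular, $u$ and $V$ are bounded and continuous.*

*Proof.* Let $v=(u(\cdot+h)-u)/h$. The equation bounds $v$ in $L^\infty H^{-1}$, uniformly in $h$. Lemma 2.1(i) and (2.6) give $\|v\|_{L^\infty H^\eta}\le C\|v\|_{L^\infty L^2}$ for some $\eta>0$. Interpolation now bounds $v$ in $L^\infty L^2$, uniformly in $h$. Hence $\partial_tu\in L^\infty L^2$.

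Since $|W|\le Cw_b$ with $b<2$, Rellich's inequality shows that $W$ is $\Delta$-bounded with relative bound zero. The equation $(-\Delta+W)u=i\partial_tu$ then gives $u\in L^\infty H^2$.

Finally, Lemma 2.1(iii) and (2.6) with $\beta=2/3$ give $\partial_tu\in L^\infty H^{3/5}$. Therefore $\Delta u=F-i\partial_tu\in L^\infty H^{3/5}$. ∎

Call $P$ *regular* if $H:=G+\frac\gamma2\rho V$ vanishes for $\rho\le\rho_*$, for some $\rho_*>0$. Regular perturbations are dense in $\mathcal P$. Indeed, if $\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$, then
$$P+\chi(\rho/\varepsilon)\Big(\frac{2\mu}q\rho^{q/2}-P\Big)\to P\quad\text{in }\mathcal P\quad\text{as }\varepsilon\to0.$$
For regular $P$,
$$W=-\gamma V+H_\rho(\rho,V)+I*H_V(\rho,V).$$
By (2.1), the functions $H_\rho(\rho,V)$ and $H_V(\rho,V)$ are supported in a ball that depends only on $A$ and $\rho_*$.

Let $B_x$ be the unit ball centred at $x$. For radial $h$ and $s\ge0$,
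$$\|h\|_{H^s(B_x)}\le C\langle x\rangle^{-2}\|h\|_{H^s},\qquad\|I*h\|_{H^s(B_x)}\le C\langle x\rangle^{-3}\|h\|_1+C\|h\|_{H^s(2B_x)}.\tag{4.1}$$
The first bound holds because $B_x$ has at least $c\langle x\rangle^4$ disjoint rotated copies. The second follows from (2.2) and interior elliptic estimates.

For space-time multi-indices $\nu$, put
$$X_d=\sum_{|\nu|\le d}\|\partial^\nu u\|_{L^\infty L^2}.$$

**Lemma 4.2.** *If $P$ is regular, then every $X_d$ is finite, and $\langle x\rangle^3\partial^\nu F\in L^\infty L^2$ for every $\nu$. Moreover, $X_8$ and the $C^3(\mathbb R\times\mathbb R^5)$ norms of $u$ and $V$ are bounded in terms of $A$, $\rho_*$, and finitely many seminorms of $P$ of order at most $25$.*

*Proof.* Suppose $u\in L^\infty H^s$ with $s>5/2$. The algebra and composition estimates in $H^s$, together with (4.1), give
$$\|\rho\|_{H^s(B_x)}\le C\langle x\rangle^{-4},\qquad\|W\|_{H^s(B_x)}\le C\langle x\rangle^{-3}.$$
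Square summation over a cover by unit balls gives $\langle x\rangle^3F\in L^\infty H^s$. By (2.7), $u\in L^\infty H^{s+1/2}$.

Starting from Lemma 4.1, we obtain every spatial Sobolev bound. Differentiating the equation and using the same product estimates gives the time derivatives, each at the cost of two space derivatives. The quantitative assertion requires only the bound in $H^{20}$. ∎

### 4.2 Emission from an equipotential

Let $V_1>0$. By (2.2), $V(t,\cdot)$ is nonincreasing in $r$ and tends to zero. It is strictly decreasing wherever $V(t,r)<V(t,0)$. So if $V(t,0)>V_1$, there is a unique radius $R(t)$ with $V(t,R(t))=V_1$. Put
$$\sigma(t)=\rho(t,R(t)).$$

For $j\in\mathbb N$, $V_1>0$ and $0<t_1\le1$, let $\mathcal B(j,V_1,t_1)$ be the set of $P\in\mathcal P$ that admit a non-radiating solution with
$$\|u\|_{L^\infty H^1}\le j,\qquad V(t,1/j)\ge V_1+1/j\ \text{ on }[0,t_1],\qquad|\sigma(t_1)-\sigma(0)|\ge1/j.\tag{4.2}$$
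For such solutions, $1/j<R(t)\le C$ on $[0,t_1]$. By (2.1), $\sigma\le C_*$ there, with $C_*=C_*(j)$.

**Proposition 4.3.** *The set $\mathcal B(j,V_1,t_1)$ is closed and has empty interior.*

*Proof.* **Step 1. Closedness.** Let $P_n\to P$, and let $u_n$ be corresponding solutions satisfying (4.2). As in Proposition 3.2, a subsequence converges weakly at every time to a solution $u$ for $P$. Formula (2.4) passes to the limit, so $u$ is non-radiating.

At each time, $\rho_n\to\rho$ and $V_n\to V$ locally uniformly away from $x=0$. Uniqueness of the level radius gives $R_n(t)\to R(t)$. Thus (4.2) holds for $u$.

**Step 2. The perturbation.** Suppose the set has an interior point. By density, it then has a regular interior point $P$. Choose $n\ge30$ such that some neighbourhood of $P$ inside the set is defined by seminorms of order at most $n-1$.

Fix an even, nonnegative $\chi\in C_c^\infty(-1,1)$ whose Fourier transform is everywhere positive. One may average, over an interval of dilations, the self-convolutions of a nonnegative even bump. For small $\ell>0$, put
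$$\delta=\ell^{3/5},\qquad\Gamma=\ell^{1/4}\mathbb Z\cap\Big[\frac1{4j},\,C_*+1\Big],$$
$$Q(\rho,V)=\ell^{\,n-1/2}\,\chi\Big(\frac{V-V_1}\ell\Big)\cos\Big(\frac\rho\ell\Big)\sum_{\rho_0\in\Gamma}\chi\Big(\frac{\rho-\rho_0}\delta\Big).$$
The function $Q$ is supported in a fixed compact subset of $(0,\infty)^2$, and
$$|\nabla^\kappa Q|\le C_\kappa\ell^{\,n-1/2-\kappa}\qquad(\kappa\geq 0).\tag{4.3}$$
Hence $P+Q\in\mathcal B(j,V_1,t_1)$ for all small $\ell$. Let $u$ be a corresponding solution, and let $F$ be its full nonlinearity. We will reach a contradiction as $\ell\to0$. From now on, all constants are independent of $\ell$. In particular, the quantitative bounds of Lemma 4.2 are uniform.

Let $\Sigma(t)$ be the set of $x$ such that $(\rho,V)(t,x)\in\operatorname{supp}Q$. It lies in a fixed ball, and $\rho\ge1/(8j)$ on it. Since $\rho$ is uniformly Lipschitz, (2.2) gives $|\partial_rV|\ge cr$ on $\Sigma(t)$. By monotonicity of $V$, for all $t\in\mathbb R$,
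$$|\Sigma(t)|\le C\int_{\Sigma(t)}r^{-3}\,dx\le C\int_{\{|V-V_1|\le\ell\}}|\partial_rV|\,dr\le C\ell .\tag{4.4}$$

**Step 3. Uniform bounds up to order $n-1$.** We claim that $X_{n-1}\le C$. Let $9\le d\le n-1$, and assume $X_{d-1}\le C$.

By Sobolev embedding and (4.1), the derivatives of $u$, $\rho$ and $V$ of order at most $d/2$ are bounded by $C\langle x\rangle^{-2}$, $C\langle x\rangle^{-4}$ and $C\langle x\rangle^{-3}$ respectively. In each product arising from the Leibniz and chain rules at order $d$, at most one factor has order greater than $d/2$. Using (4.1) again, we obtain for $|\nu|\le d$
$$\|\partial^\nu\rho\|_{L^2(B_x)}+\|\partial^\nu V\|_{L^2(B_x)}\le C\langle x\rangle^{-3}(1+X_d).$$

The same bound holds for $\partial^\nu W$. To see this, note that by (4.3) all chain-rule coefficients are uniformly bounded, with one exception. The exception is the term in which $n-1$ derivatives fall on $\nabla Q$. All its other factors are first derivatives, so it is $O(\ell^{-1/2}\mathbf 1_{\Sigma(t)})$. By (4.4), it is bounded in $L^2$.

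Square summation over unit balls gives
$$\|\langle x\rangle^a\partial^\nu F\|_{L^\infty L^2}\le C(1+X_d),\qquad|\nu|\le d.$$
By (2.7), $\|\partial^\nu u\|_{L^\infty H^{1/2}}\le C(1+X_d)$. The induction hypothesis and the equation give $\|\partial^\nu u\|_{L^\infty H^{-2}}\le C$. Interpolating, we find $X_d\le C(1+X_d)^{4/5}$. Since $X_d$ is finite by Lemma 4.2, the claim follows.

**Step 4. The $n$-th time derivative.** Put $v=\partial_t^nu$ and $Y=\|v\|_{L^\infty L^2}<\infty$. Write
$$S:=\partial_t^n(Q_\rho u)=S_1+S_2,\qquad\partial_t^n\big(Q_V(\rho,V)\big)=h_1+h_2 .$$
Here $S_1$ and $h_1$ collect the terms in which at least $n-1$ derivatives fall on $\nabla Q$. The other factors in those terms have order at most two. Hence
$$|S_1|+|h_1|\le C\ell^{-3/2}\mathbf 1_{\Sigma(t)},\qquad\|S_2\|_2+\|h_2\|_2\le C(1+Y).$$

Set $g_1=(I*h_1)u$, and define $g_2$ by
$$\partial_t^nF=S+g_1+g_2 .$$
The only derivative of $u$ of order $n$ that occurs in $g_2$ is $v$. The product estimates of Step 3 therefore give $\|\langle x\rangle^ag_2\|_2\le C(1+Y)$.

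By (2.2) and (4.4), $|I*h_1|+r|\nabla I*h_1|\le C\ell^{-1/2}\langle x\rangle^{-3}$. Thus
$$\|\langle x\rangle^ag_1\|_{L^\infty H^1}\le C\ell^{-1/2}.\tag{4.5}$$
Testing $S_1$ against radial functions, and using (2.1) and (4.4), gives $\|\langle x\rangle^aS_1\|_{H^{-2/3}}\le C\ell^{-1/2}$.

Now (2.7) yields $\|v\|_{L^\infty H^{1/4}}\le C(\ell^{-1/2}+Y)$. Step 3 and the equation give $\|v\|_{L^\infty H^{-2}}\le C$. By interpolation, $Y\le C(\ell^{-1/2}+Y)^{8/9}$, so $Y\le C\ell^{-4/9}$. Consequently,
$$\|\langle x\rangle^ag_2\|_{L^\infty L^2}\le C\ell^{-4/9}.\tag{4.6}$$

**Step 5. A test wave.** By (4.2) and the uniform $C^3$ bounds, $V(t,1/j)\ge V_1+1/(2j)$ on a fixed neighbourhood of $[0,t_1]$. On this neighbourhood, (2.2) bounds the mass enclosed by $R(t)$ from below. Hence $|\partial_rV(t,R(t))|\ge c$, and $R$ and $\sigma$ are uniformly bounded in $C^2$.

By (4.2) and the mean value theorem, there is a time in $[0,t_1]$ at which $\sigma\ge1/(2j)$ and $|\sigma'|\ge1/(2j)$. Within $O(\ell^{1/4})$ of this time, $\sigma$ takes a value $\rho_0\in\Gamma$. After a time translation, we may assume that
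$$\sigma(0)=\rho_0\in\Gamma,\qquad c\le|\sigma'(0)|\le C .$$
Put
$$r_0=R(0),\qquad k=\big(|\sigma'(0)|/\ell\big)^{1/2}\simeq\ell^{-1/2},\qquad D=(k\delta)^{-1}\simeq\ell^{-1/10}.$$

Let $\mathsf j(z)=z^{-1}\sin z-\cos z$. The function $r^{-2}\mathsf j(\xi r)$ is the regular radial solution of $-\Delta f=\xi^2f$ in $\mathbb R^5$. Define
$$\varphi(t,x)=r^{-2}\int\chi(z)\,e^{-i\xi^2t}\,\mathsf j(\xi r)\,\mathsf j(\xi r_0)\,dz,\qquad\xi=k+Dz .$$
This is a free wave with Schwartz data and frequencies comparable to $k$.

We can write $\mathsf j(z)=e^{iz}m_+(z)+e^{-iz}m_-(z)$, where all $z^\kappa m_\pm^{(\kappa)}$ are bounded on $(0,\infty)$. Integration by parts then gives $r^2|\varphi(0,x)|\le C_m\langle D(r-r_0)\rangle^{-m}$ for every $m$. Hence
$$\|\langle x\rangle^a\varphi(0)\|_2\le CD^{-1/2}\le C\ell^{1/20}.$$
By (2.3) with $\beta=0$,
$$\int_{\mathbb R}\|\langle x\rangle^{-a}\varphi(t)\|_2\,dt\le Ck^{-1}\ell^{1/20}.$$

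Apply (2.5) to the pair $(v,\partial_t^nF)$. In the pairing with $g_1$, frequency localization gains an extra factor $k^{-1}$ from the $H^1$ bound (4.5). Together with (4.6), this gives
$$J:=\Big|\int\langle S,\varphi\rangle\,dt\Big|\le C\ell^{1/20}\big(k^{-2}\ell^{-1/2}+k^{-1}\ell^{-4/9}\big)\le C\ell^{\frac1{20}+\frac1{18}}.\tag{4.7}$$

**Step 6. A lower bound for $J$.** Integration by parts in time gives
$$J=\Big|\iint Q_\rho\,u\,\overline{\partial_t^n\varphi}\,dx\,dt\Big| .$$
Fix a small $c_0>0$. For $|t|\ge c_0\ell^{1/4}$ we have $k|t|\ge c\ell^{-1/4}$. Non-stationary phase then gives
$$|\partial_t^n\varphi|\le C_mk^{2n+2}(k|t|)^{-m}$$
on the fixed ball containing $\Sigma(t)$. These times contribute $O(\ell^m)$ for every $m$.

For $|t|\le c_0\ell^{1/4}$, points of $\Sigma(t)$ satisfy $r=R(t)+O(\ell)$ and $\rho=\sigma(t)+O(\ell)$. If $c_0$ is small, only the summand of $Q$ centred at $\rho_0$ contributes, and it does so only for $|t|\le C\delta$. Write
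$$t=\delta\tau,\qquad r=R(t)+\ell y,$$
so that $\tau$ and $y$ are bounded. Let $V'$ and $\rho'$ be the radial derivatives of $V$ and $\rho$ at $(0,r_0)$. Then $|V'|\simeq1$ and $|\rho'|\le C$. Since $\delta^2\ll\ell\ll\delta$, Taylor's formula gives
$$Q_\rho=-\ell^{\,n-3/2}\Big[\chi(V'y)\,\chi(\sigma'(0)\tau)\,\sin\Big(\frac{\rho_0+\sigma'(0)t}\ell+\rho'y\Big)+o(1)\Big],$$
and $u=u(0,r_0)+o(1)$.

In the same region,
$$\xi^2t=k^2t+2z\tau+o(1),\qquad\mathsf j(\xi r)\,\mathsf j(\xi r_0)=\tfrac12+\tfrac12\cos\big(\xi(r+r_0)\big)+o(1).$$
The cosine contributes $o(1)$ to the $z$-integral, because $D\to\infty$. Therefore
$$\partial_t^n\varphi=\frac{(-ik^2)^n}{2r_0^2}\,e^{-ik^2t}\big(\widehat\chi(2\tau)+o(1)\big).$$

Expand the sine into two exponentials. Since $|\sigma'(0)|/\ell=k^2$, one of them cancels the time oscillation of $\overline{\partial_t^n\varphi}$. The other leaves the factor $e^{2ik^2\delta\tau}$. Its contribution is of lower order, because $k^2\delta\to\infty$. We obtain
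$$J\ge c\,\ell^{\,n-3/2}k^{2n}\,\ell\delta\left[\frac{\widehat\chi(\rho'/V')}{|V'|}\int\chi(\sigma'(0)\tau)\,\widehat\chi(2\tau)\,d\tau-o(1)\right].$$
Here we used $r_0\simeq1$ and $|u(0,r_0)|^2=\rho_0\ge1/(4j)$.

All the parameters stay in compact sets, and $\widehat\chi>0$. Hence
$$J\ge c\,\ell^{-1/2}\delta=c\,\ell^{1/10}.$$
Since $\frac1{20}+\frac1{18}>\frac1{10}$, this contradicts (4.7) for small $\ell$. ∎

### 4.3 From static equipotentials to standing waves

Define
$$\mathcal R=\mathcal P\setminus\bigcup\mathcal B(j,V_1,t_1),$$
where the union runs over $j\in\mathbb N$ and rational $V_1>0$, $t_1\in(0,1]$. By Proposition 4.3 and Baire's theorem, $\mathcal R$ is a dense $G_\delta$ set.

**Proof of Theorem 1.2.** Let $P\in\mathcal R$, and let $u\ne0$ be a non-radiating solution.

**Step 1. The density is static.** Fix $t_0$ and $0<z_*<V(t_0,0)$. Let $\mathcal J$ be the maximal open interval containing $t_0$ on which $V(t,0)>z_*$.

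Consider a rational level $V_1\le z_*$. On each compact subinterval of $\mathcal J$, the first two conditions in (4.2) hold for all large $j$. By the definition of $\mathcal R$, time translation and continuity, $\sigma$ is constant on $\mathcal J$. By continuity in the level, there is a continuous function $\Phi$, independent of $t\in\mathcal J$, such that
$$\rho=\Phi(V)\qquad\text{wherever }0<V\le z_*.$$

For fixed $t\in\mathcal J$, use $z=V$ as the independent variable. Set $y=r^{-3}$ and $m=\int_0^r\rho s^4\,ds$. By (2.2),
$$\frac{dy}{dz}=\frac3m,\qquad\frac{d(m^2)}{dz}=-2\Phi(z)\,y^{-8/3},\qquad y(0)=0,\quad m(0)=\frac{M(u)}{|\mathbb S^4|}.$$
On $(0,z_*]$, the function $m$ is bounded below, $y\simeq z$, and $\Phi(z)z^{-8/3}$ is integrable.

Let $(y,m)$ and $(\tilde y,\tilde m)$ correspond to two times in $\mathcal J$. By mass conservation, they have the same values at $z=0$. Put $e(z)=\sup_{(0,z]}|m-\tilde m|$. Then
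$$|y(z)-\tilde y(z)|\le Cz\,e(z),\qquad e(z)\le C\int_0^z\Phi(\zeta)\,\zeta^{-8/3}e(\zeta)\,d\zeta .$$
Gronwall's inequality gives $e=0$.

Thus, on $\mathcal J$, the radius of the level $z_*$ is independent of time. So are the density outside that sphere and the positive mass inside it. At a finite endpoint of $\mathcal J$, the enclosed mass would still be positive. This would force $V(t,0)>z_*$ there, contrary to maximality. Hence $\mathcal J=\mathbb R$.

Now let $z_*\uparrow V(t_0,0)$. The enclosed mass tends to zero, so $\rho(t,\cdot)=\rho(t_0,\cdot)$ for every $t$. In particular, $W$ is independent of time.

**Step 2. There is only one frequency.** The radial current $\operatorname{Im}(\bar u\nabla u)$ is integrable and divergence-free, so it vanishes. On an annulus where $\rho>0$, we therefore have $u=\sqrt{\rho(r)}\,e^{i\theta(t)}$. The equation shows that $\theta'$ is a constant $\lambda$.

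For $h\in\mathbb R$, the function $f(t)=u(t+h)-e^{i\lambda h}u(t)$ vanishes on this annulus for all $t$. It solves
$$\partial_r^2f+\frac4r\partial_rf=(W-i\partial_t)f .$$
Convolve $f$ in time with a Schwartz function whose Fourier transform has compact support. On bounded functions with spectrum in that compact set, $\partial_t$ is a bounded operator. The equation is then a linear ODE in $r>0$ with values in a Banach space. By uniqueness for this ODE, the convolution vanishes identically.

Hence $f=0$ for every $h$, and $u(t)=e^{i\lambda t}u(0)$. ∎

## 5. Dynamic properties of solutions

**Proof of Theorem 1.1.** By Proposition 3.2, the continuous curve $\psi(t)-e^{it\Delta}\psi_+$ has precompact range in $H^1$. Its limit set $\mathcal K$ is nonempty, compact and connected, and it attracts the curve. Each element of $\mathcal K$ is the initial value of a non-radiating solution. By Theorem 1.2, $\mathcal K\subset\mathcal S_P$.

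For $u\in\mathcal K$, choose $t_n\to\infty$ such that
$$\psi(t_n)=e^{it_n\Delta}\psi_++u+o(1)\quad\text{in }H^1.\tag{5.1}$$
The free wave tends weakly to zero, so the mass and the kinetic energy decouple. The functional $\int G(\rho,V)\,dx$ is weakly sequentially continuous on $H^1_r$. This follows from (2.2) and the compact embeddings $H^1_r\subset L^m$ for $2<m<10/3$. The conservation laws now give (1.3). The last assertion follows from Proposition 3.1. ∎

**Proof of Corollary 1.3.** Part (i) and the first assertion of (ii) follow from (1.3).

To find data of negative energy, take $\psi_0=\phi(\cdot/R)$ with $\phi\in C_c^\infty$ radial and nonzero. The Hartree term contributes $-c\gamma R^7$ to the energy, while all the other terms are $O(R^5)$.

For (iii), use (5.1) and choose $o_n\in\mathcal O$ with $\|\psi(t_n)-o_n\|_{H^1}\le\varepsilon$. Along a subsequence, $o_n\to o\in\mathcal O$. Then
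$$\|\psi(t_n)-o_n\|_{H^1}^2\to\|u-o\|_{H^1}^2+\|\psi_+\|_{H^1}^2,$$
which proves the claim. ∎

**Proof of Theorem 1.4.** The perturbation now contributes only $P_\rho(\rho,\langle x\rangle)$ to $W$. The function $\langle x\rangle$ is time-independent, and its derivatives of positive order are bounded. Hence Sections 2, 3 and 4.1 apply, with the term $I*P_V$ omitted.

For rational $r_1>0$ and $t_1\in(0,1]$, replace the last two conditions in (4.2) by
$$|\rho(t_1,r_1)-\rho(0,r_1)|\ge1/j.$$
Use the same perturbation $Q$, with $V$ replaced by $\langle x\rangle$ and $V_1=\langle r_1\rangle$. Then $R(t)\equiv r_1$, estimate (4.4) is immediate, and $g_1$ is absent. The proof of Proposition 4.3 is otherwise unchanged.

Outside the resulting countable union of closed nowhere dense sets, every non-radiating solution has static density. Step 2 of the proof of Theorem 1.2 shows that it is a standing wave. The two preceding proofs then apply. ∎
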